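\documentclass[a4paper,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\im}{Im}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}
\title{Proof of the Lower Bound in the Refined BMV Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 15A16, 15A45; Secondary 44A10, 46L51}
\keywords{BMV conjecture, Stahl's theorem, trace inequalities, Weyl calculus}

\begin{abstract}
By Stahl's theorem, $f(t)=\Tr\exp(A-tB)$ is completely monotonic if $A$ is Hermitian and $B$ is positive semidefinite. We prove the quantitative form $(-1)^nf^{(n)}(t)\geq\Tr(Be^{(A-tB)/n})^n$, in which the number of factors is optimal. It is derived from an inequality for the average trace of all words in two positive matrices. That inequality also proves the lower bound in H\"agele's refined BMV conjecture, in every dimension and in every finite von Neumann algebra.
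\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Conjecture}

Let $A$ be a Hermitian and $B$ a positive semidefinite $d\times d$ matrix. Stahl \cite{Stahl} proved the conjecture of Bessis, Moussa and Villani \cite{BMV} that
\begin{equation}\label{f}
f(t):=\Tr e^{A-tB}
\end{equation}
is the Laplace transform of a positive measure $\mu_{A,B}$ on $[0,\infty)$. Equivalently, $(-1)^nf^{(n)}\geq0$ for all $n$.

Let $\cA_{n,m}(A,B)$ be the average of the traces of the $\binom{n+m}{n}$ words with $n$ letters $A$ and $m$ letters $B$. By Lieb and Seiringer \cite{LS}, Stahl's theorem is equivalent to $\cA_{n,m}(A,B)\geq0$ for all positive semidefinite $A$ and $B$. H\"agele \cite{OQP} conjectured the refinement
\begin{equation}\label{refined}
\Tr e^{nH+mK}\,\leq\,\cA_{n,m}(e^H,e^K)\,\leq\,\Tr e^{nH}e^{mK}
\end{equation}
for Hermitian $H$ and $K$. The upper bound was disproved by Cha and Lee \cite{ChaLee}. The lower bound contains both the Golden--Thompson inequality and Stahl's theorem. In this article we prove it in a stronger form, and we deduce a sharp lower bound for each derivative of (\ref{f}).

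\subsection{Earlier Results}

Stahl's proof has been simplified in \cite{Eremenko}. Hein\"avaara \cite{Hein} gave a different proof, in which the theorem follows from the existence of a positive ``tracial joint spectral measure'' on the plane. Recently the theorem has been extended to finite von Neumann algebras \cite{PRT}.

Two kinds of lower bounds for $\cA_{n,m}$ have been studied. For $A,B\geq0$, H\"agele \cite{Haegele} formulated the inequality
\begin{equation}\label{E}
\cA_{n,m}(A,B)\,\geq\,\Tr(AB^{m/n})^n
\end{equation}
(we have interchanged the letters), and observed that it implies the lower bound in (\ref{refined}). Here and below, $\Tr(X)^n$ means $\Tr(X^n)$. He proved (\ref{E}) for $n\leq2$, for $d\leq2$, and, with a computer certificate, for $d=n=3$ and $m\in\{3,4\}$. For $d\geq4$ the lower bound in (\ref{refined}) remained open even for $n=m=3$.

The second kind involves the pinching $E_A(X):=\sum_jP_jXP_j$, where the $P_j$ are the spectral projections of $A$. Dinh, Le and Vuong \cite{DLV} proved the inequality
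\begin{equation}\label{pinch}
\cA_{n,m}(A,B)\,\geq\,\Tr A^nE_A(B)^m,
\end{equation}
which had been conjectured in \cite{Dinh}; see \cite{DLH} for von Neumann algebras.

\subsection{Two Groups of Examples}

To compare lower bounds we use the scale
\[
T_k(X,Y):=\Tr\bigl(Y^{1/(2k)}X^{1/k}Y^{1/(2k)}\bigr)^k,\qquad X,Y\geq0,\quad k>0.
\]
By the Araki--Lieb--Thirring inequality \cite{LT,Araki} and the Lie product formula,
\begin{equation}\label{ALT}
T_k(X,Y)\text{ is non-increasing in }k,\qquad \lim_{k\to\infty}T_k(e^H,e^K)=\Tr e^{H+K}.
\end{equation}
The right-hand side of (\ref{E}) is $T_n(A^n,B^m)$.

\subsubsection{Commuting Matrices}

If $AB=BA$, then $(-1)^nf^{(n)}(t)=T_k(B^n,e^{A-tB})$ for every $k$. If also $A\geq0$, then $\cA_{n,m}(A,B)=T_k(A^n,B^m)$ for every $k$. So none of the bounds below can be improved by a constant factor.

\subsubsection{Two Projections}

The next examples show how small $k$ may be. We put
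\begin{equation}\label{kstar}
k_*:=\frac{nm}{n+m-1}.
\end{equation}

\begin{proposition}\label{prop1}
Let $P$ and $Q$ be orthogonal projections of rank one in $\C^2$ with $c:=\Tr PQ\in(0,1)$. Let $n,m\geq1$ and $k>0$.

(i) If $A=-\tau(I-Q)$ and $B=P$, then $(-1)^nf^{(n)}(0)\to c^n$ and $T_k(B^n,e^A)\to c^k$ as $\tau\to\infty$.

(ii) We have $T_k(P^n,Q^m)=\Tr P^nE_P(Q^{m/k})^k=c^k$, and
\[
\cA_{n,m}(P,Q)=1-k_*(1-c)+O((1-c)^2)\quad\text{as }c\to1.
\]
\end{proposition}

The proof is given in Section \ref{sec7}.

\subsection{The Main Results}

The first theorem is the quantitative form of Stahl's theorem.

\begin{theorem}\label{thm1}
Let $A$ be Hermitian and $B$ positive semidefinite. For all $n\geq1$ and $t\in\R$ we have
\begin{equation}\label{main1}
(-1)^nf^{(n)}(t)\,\geq\,\Tr\bigl(Be^{(A-tB)/n}\bigr)^n.
\end{equation}
For $n\geq2$, equality holds if and only if $AB=BA$. The bound $(-1)^nf^{(n)}(t)\geq T_k(B^n,e^{A-tB})$ is valid for all such $A$, $B$ and $t$ if and only if $k\geq n$.
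\end{theorem}

In particular, the moments of Stahl's measure satisfy $\int s^n\,d\mu_{A,B}(s)\geq\Tr(Be^{A/n})^n$. Theorem \ref{thm1} is a limiting case of the next result.

\begin{theorem}\label{thm2}
Inequality (\ref{E}) holds for all positive semidefinite $A$ and $B$ and all $n,m\geq1$. For $n\geq2$, equality holds if and only if $AB=BA$.
\end{theorem}

\begin{corollary}\label{cor1}
For all Hermitian $H$ and $K$ and all $n,m\geq1$ we have
\[
\cA_{n,m}(e^H,e^K)\,\geq\,\Tr e^{nH+mK}.
\]
If $n+m\geq3$, equality holds if and only if $HK=KH$.
\end{corollary}

The same method improves (\ref{pinch}), which is the case $k=m$ of the following theorem, and it gives the exact range of exponents.

\begin{theorem}\label{thm3}
Let $n,m\geq2$ and $k>0$. The inequality
\begin{equation}\label{main3}
\cA_{n,m}(A,B)\,\geq\,\Tr A^nE_A(B^{m/k})^k
\end{equation}
holds for all positive semidefinite $A$ and $B$ if and only if $k\geq k_*$.
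\end{theorem}

\begin{remark}
One natural question is not settled here. By Theorem \ref{thm2}, symmetry and Proposition \ref{prop1}, the least $k$ for which $\cA_{n,m}(A,B)\geq T_k(A^n,B^m)$ always holds lies between $k_*$ and $\min(n,m)$. These two numbers differ by a factor less than $2$, and their ratio tends to $1$ as $m\to\infty$ with $n$ fixed. Theorem \ref{thm3} shows that $k_*$ is admissible when $A$ is a projection. We have not been able to prove this for general $A$ and $B$.
\end{remark}

All three theorems come from a semi-explicit representation of $\cA_{n,m}$, which requires some notation. We fix real numbers $p,q>0$ with
\begin{equation}\label{pq}
\frac1p+\frac1q\geq1.
\end{equation}

\begin{lemma}\label{lem1}
For $0<\varphi<\pi/(p+q)$ let
\[
\xi(\varphi):=\frac{\sin p\varphi}{\sin(p+q)\varphi}\,e^{iq\varphi},\qquad z(\varphi):=\xi(\varphi)^p\,(1-\xi(\varphi))^q,
\]
with principal branches. Then $z$ is an increasing bijection onto $(z_0,\infty)$, where $z_0:=p^pq^q/(p+q)^{p+q}$. The function $h$ defined by
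\begin{equation}\label{h}
h(z(\varphi)):=\frac1\pi\,|\xi(\varphi)|^{-p}\sin(pq\varphi),\qquad h:=0\ \text{ on }(0,z_0],
\end{equation}
is continuous, bounded and non-negative on $(0,\infty)$.
\end{lemma}

\begin{proof}
The addition theorem for the sine gives $1-\xi=e^{-ip\varphi}\sin q\varphi/\sin(p+q)\varphi$, so $z>0$. Since $\xi$ is not real and $\arg\xi=q\varphi$, both factors in $z'/z=(p/\xi-q/(1-\xi))\,\xi'$ are different from zero. At the two ends of the interval, $\xi$ tends to $p/(p+q)$ and $\infty$, and $z$ tends to $z_0$ and $\infty$. This proves the first assertion, and shows that $h(z(\varphi))$ tends to $0$ at both ends. Finally, (\ref{pq}) implies $pq\varphi<\pi$, so $h\geq0$.
\end{proof}

For $\lambda>0$ we define a positive measure on the quadrant $(0,\infty)^2$ by
\begin{equation}\label{nu}
d\nu_\lambda(x,y):=\lambda\,x^{p-2}y^{-1}h(\lambda x^py^q)\,dx\,dy.
\end{equation}
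For $a,b>0$ we put
\begin{equation}\label{ell}
\ell(a):=\int_1^a\alpha^{-p}d\alpha,\quad a_\lambda(b):=(\lambda b^{-q})^{1/p},\quad \kappa_\lambda(b):=\lambda\,\ell(a_\lambda(b))-a_\lambda(b)\,b^q.
\end{equation}
Let $N(X):=\Tr1_{(-\infty,1)}(X)$ be the number of eigenvalues of a Hermitian matrix $X$ that are less than $1$.

\begin{theorem}\label{thm4}
For positive definite $A$ and $B$ and $\lambda>0$ define
\begin{equation}\label{Phi}
\Phi_\lambda(A,B):=\Tr\bigl(AB^q-\lambda\,\ell(A)+\kappa_\lambda(B)\bigr)-\int N(xA+yB)\,d\nu_\lambda(x,y).
\end{equation}

(i) The function $\lambda\mapsto\Phi_\lambda(A,B)$ is continuous, and it vanishes for $\lambda>\|A\|^p\|B\|^q$. If $k>1$ is real and $n=1+p(k-1)$ and $m=qk$ are integers, then
\begin{equation}\label{rep}
\cA_{n,m}(A,B)=nk(k-1)\int_0^\infty\lambda^{k-2}\,\Phi_\lambda(A,B)\,d\lambda.
\end{equation}

(ii) We have $\Phi_\lambda(A,B)\geq0$. More strongly, for every positive definite $A'\leq A$,
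\begin{equation}\label{master}
\Phi_\lambda(A,B)\,\geq\,\Tr(A-A')B^q-\lambda\Tr\bigl(\ell(A)-\ell(A')\bigr).
\end{equation}
\end{theorem}

Formula (\ref{Phi}) writes a non-negative quantity as an explicit trace minus a term that decreases with $A$. Truncating $A$ therefore produces lower bounds. The model for this argument is the proof of the sharp Lieb--Thirring inequality with exponent $3/2$ from a trace formula \cite{LT,LW}, followed by the passage to higher exponents in \cite{AL}.

\subsection{Outline of the Paper}

Section \ref{sec2} fixes the setting. All proofs are written so that the inequalities, their equality cases and Theorem \ref{thm4} hold in every finite von Neumann algebra. Section \ref{sec3} introduces a distribution whose moments are the numbers $\cA_{n,m}$, and proves the scalar identity behind (\ref{Phi}). The two parts of Theorem \ref{thm4} are proved in Sections \ref{sec4} and \ref{sec5}. The other results are deduced in Section \ref{sec6}, and Section \ref{sec7} treats the examples.

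\section{Technical Assumptions}\label{sec2}

\noindent\textbf{Assumption 1.} \emph{All operators belong to a von Neumann algebra $\cM$ with a faithful normal finite trace $\Tr$.}\medskip

We read ``positive definite'' as ``positive and invertible'', we write $\sigma(A)$ for the spectrum of $A$, and $E_A$ is the trace-preserving conditional expectation onto the commutant of $A$ in $\cM$. Statement (\ref{ALT}) remains true \cite{Kosaki}. We use three further standard facts, which are elementary for matrices.

\begin{enumerate}
\item[(F1)] The determinant $\Det X:=\exp\Tr\log|X|$ is multiplicative on invertible elements \cite{FK}.

\item[(F2)] For each $S\in\cM$ there is a positive measure $\beta_S$ on $\sigma(S)$, of mass $\Tr I$, such that $\Tr S=\int\zeta\,d\beta_S(\zeta)$ and $\log\Det(I-wS)=\int\log|1-w\zeta|\,d\beta_S(\zeta)$ for $w\in\C$ \cite{Brown}. For matrices, $\beta_S$ counts the eigenvalues.

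\item[(F3)] If $X'\leq X$, then $N(X)\leq N(X')$. Indeed, the projections $1_{(-\infty,1)}(X)$ and $1_{[1,\infty)}(X')$ have trivial intersection, so their traces add up to at most $\Tr I$.
\end{enumerate}

\noindent\textbf{Assumption 2.} \emph{In Sections \ref{sec4} and \ref{sec5}, the operators $A$ and $B$ are positive definite, and $p,q$ satisfy (\ref{pq}).}\medskip

The restriction to positive definite operators is removed in Section \ref{sec6} by passing to $A+\varepsilon I$ and $B+\varepsilon I$.

\section{Preparatory Results}\label{sec3}

\subsection{The Weyl Distribution}

In this subsection $A$ and $B$ are arbitrary Hermitian elements, and
\[
R:=[\min\sigma(A),\max\sigma(A)]\times[\min\sigma(B),\max\sigma(B)].
\]
Let $\varsigma_{A,B}$ be the finite positive measure on $\sigma(B)\times\sigma(B)$ with
\[
\int g_1(b)\,g_2(b')\,d\varsigma_{A,B}(b,b')=\Tr A\,g_1(B)\,A\,g_2(B).
\]
It is the joint spectral measure of left and right multiplication by $B$ in the vector $A\in L^2(\cM)$. For matrices with $B=\operatorname{diag}(b_i)$ it equals $\sum|a_{ij}|^2\delta_{(b_i,b_j)}$. Testing with polynomials shows that $\varsigma_{A,B}$ depends weakly continuously on $(A,B)$. Since $\int(b-b')^2d\varsigma_{A,B}=\Tr|AB-BA|^2$, the measure is concentrated on the diagonal if and only if $AB=BA$.

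The next lemma describes the trace of the Weyl functional calculus \cite{Anderson}.

\begin{lemma}\label{lem2}
There is a unique distribution $W=W_{A,B}$ in the variables $(a,b)$, supported in $R$, such that
\begin{equation}\label{W}
W(e^{xa+yb})=\Tr e^{xA+yB}\quad\text{for all }x,y\in\C.
\end{equation}
We have $W(a^nb^m)=\cA_{n,m}(A,B)$. If $g$ is a function of one variable such that the argument of $W$ is smooth near $R$, then
\begin{align}
W(g(xa+yb))&=\Tr g(xA+yB)\quad\text{for }x,y\in\R,\label{W1}\\
W(a\,g(b))&=\Tr A\,g(B),\label{W2}\\
W(a^2g(b))&=\int\!\!\int_0^1g((1-\tau)b+\tau b')\,d\tau\,d\varsigma_{A,B}(b,b').\label{W3}
\end{align}
\end{lemma}

\begin{proof}
For Hermitian $X$ and $Y$ the Lie product formula gives $\|e^{X+iY}\|\leq e^{\max\sigma(X)}$. Hence the right-hand side of (\ref{W}) is an entire function that is bounded in modulus by $\Tr I\cdot\exp\max_R(a\operatorname{Re}x+b\operatorname{Re}y)$. The Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{Hoermander} yields $W$.

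Comparing Taylor coefficients in (\ref{W}) gives the formula for $W(a^nb^m)$, and also (\ref{W1}) for polynomials $g$. By cyclicity of the trace,
\[
\cA_{1,m}=\Tr AB^m,\qquad \cA_{2,m}=\frac1{m+1}\sum_{j=0}^m\Tr AB^jAB^{m-j}.
\]
These are (\ref{W2}) and (\ref{W3}) for $g(b)=b^m$. The general case follows since polynomials are dense in the smooth functions on a compact interval.
\end{proof}

\subsection{A Scalar Identity}\label{sec32}

For $a,b,\lambda>0$ we define
\begin{equation}\label{Gpm}
G^+_\lambda(a,b):=\int_0^a(b^q-\lambda\alpha^{-p})_+\,d\alpha,\qquad
G^-_\lambda(a,b):=\int_a^\infty(\lambda\alpha^{-p}-b^q)_+\,d\alpha.
\end{equation}
The function $G_\lambda^+$ vanishes for $a^pb^q\leq\lambda$, and $G^-_\lambda$ vanishes for $a^pb^q\geq\lambda$. With the notation (\ref{ell}), elementary integration gives
\begin{gather}
G_\lambda:=G^+_\lambda+G^-_\lambda=ab^q-\lambda\,\ell(a)+\kappa_\lambda(b),\label{G}\\
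G^+_\lambda(a,b)=(a-a')\,b^q-\lambda\,(\ell(a)-\ell(a')),\qquad a':=\min(a,a_\lambda(b)).\label{Gtrunc}
\end{gather}
For $k>1$ we have $k(k-1)\int_0^\infty\lambda^{k-2}(b^q-\lambda\alpha^{-p})_+\,d\lambda=\alpha^{p(k-1)}b^{qk}$. Integration in $\alpha$ gives
\begin{equation}\label{layer}
nk(k-1)\int_0^\infty\lambda^{k-2}\,G^+_\lambda(a,b)\,d\lambda=a^nb^m,\qquad n=1+p(k-1),\quad m=qk.
\end{equation}

The key point is that $G^-_\lambda$ is a positive superposition of indicator functions of half-planes.

\begin{lemma}\label{lem3}
For all $a,b,\lambda>0$ we have
\begin{equation}\label{crofton}
G^-_\lambda(a,b)=\nu_\lambda\bigl(\{(x,y):xa+yb<1\}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We first compute the Mellin transform of $h$. Cauchy's beta integral \cite[(5.12.8)]{DLMF} states that
\[
\frac1{2\pi i}\int_{c-i\infty}^{c+i\infty}\xi^{-r}(1-\xi)^{-s}d\xi=\frac{\Gamma(r+s-1)}{\Gamma(r)\Gamma(s)}\qquad(0<c<1,\ \ r,s>0,\ \ r+s>1).
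\]
Let $w>0$, and take $r=pw+p+1$, $s=qw$ and $c=p/(p+q)$. The integrand is analytic off $(-\infty,0]\cup[1,\infty)$ and is $O(|\xi|^{-1-p})$ at infinity. So we may move the path to the curve $\xi(\varphi)$ of Lemma \ref{lem1} together with its mirror image. On that curve the integrand equals $z^{-w}\xi^{-p-1}$ with $z$ real, and $\pi h(z)=\im(-\xi^{-p})$. Therefore
\[
\frac{\Gamma((p+q)w+p)}{\Gamma(pw+p+1)\,\Gamma(qw)}=\frac1p\int_{z_0}^\infty z^{-w}\,dh(z)=\frac wp\int_0^\infty z^{-w-1}h(z)\,dz.
\]
In terms of Euler's beta function $\mathrm B$ this reads
\begin{equation}\label{mellin}
\int_0^\infty z^{-w-1}h(z)\,dz=\frac1{w(w+1)\,\mathrm B(pw+p,qw)}.
\end{equation}

Next, consider
\[
J(u):=\int_0^1\frac{\tau^{p-1}}{1-\tau}\;h\Bigl(\frac{\tau^p(1-\tau)^q}u\Bigr)\,d\tau,\qquad u>0.
\]
This function is continuous and non-negative. It vanishes for $u\geq1$, because $\tau^p(1-\tau)^q\leq z_0$. By Tonelli's theorem and (\ref{mellin}),
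\[
\int_0^1u^{w-1}J(u)\,du=\mathrm B(pw+p,qw)\int_0^\infty z^{-w-1}h(z)\,dz=\frac1{w(w+1)}.
\]
The function $1-u$ has the same moments on $(0,1)$. Hence $J(u)=(1-u)_+$.

Finally, the set in (\ref{crofton}) is parametrized by $x=\tau/\alpha$ and $y=(1-\tau)/b$ with $0<\tau<1$ and $\alpha>a$. Here $dx\,dy=\tau\alpha^{-2}b^{-1}d\tau\,d\alpha$. By (\ref{nu}), the measure of the set is
\[
\int_a^\infty\lambda\alpha^{-p}J(\alpha^pb^q/\lambda)\,d\alpha=\int_a^\infty(\lambda\alpha^{-p}-b^q)_+\,d\alpha.\qedhere
\]
\end{proof}

Up to a change of variable and a power factor, $h$ is the density of a Raney distribution. For the positivity of these densities see \cite{MPZ}, and for their trigonometric parametrization see \cite{FL}.

\section{First Part of the Proof of Theorem \ref{thm4}}\label{sec4}

By Assumption 2, the rectangle $R$ lies in the open quadrant, and $N(xA+yB)=0$ when $x+y$ is large. The density of $\nu_\lambda$ vanishes for $\lambda x^py^q\leq z_0$. So, locally uniformly in $\lambda$, the integral in (\ref{Phi}) extends over a compact subset of the open quadrant. Since $h$ is continuous, $\Phi_\lambda:=\Phi_\lambda(A,B)$ is finite and continuous in $\lambda$.

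The functions $G_\lambda^\pm$ are not smooth, so we average them before applying $W$. For $\chi\in C_c^\infty(0,\infty)$ put $G^\pm_\chi:=\int\chi(\lambda)\,G^\pm_\lambda\,d\lambda$.

\begin{lemma}\label{lem4}
The functions $G^\pm_\chi$ are smooth on $(0,\infty)^2$, and
\begin{equation}\label{PhiW}
W(G^+_\chi)=\int\chi(\lambda)\,\Phi_\lambda\,d\lambda.
\end{equation}
\end{lemma}

\begin{proof}
The measure $\int\chi(\lambda)\,\nu_\lambda\,d\lambda$ has the density
\[
\varrho(x,y)=x^{p-2}y^{-1}\int\lambda\,\chi(\lambda)\,h(\lambda x^py^q)\,d\lambda.
\]
The substitution $z=\lambda x^py^q$ shows that $\varrho$ is smooth on the open quadrant. It vanishes where $x^py^q$ is small, so its extension by zero is smooth on $\R^2$. Therefore
\[
\psi_\tau(u):=\int_0^{1/u}\varrho(r\tau,r(1-\tau))\,r\,dr
\]
is smooth in $(\tau,u)\in[0,1]\times(0,\infty)$. Using the coordinates $(x,y)=(r\tau,r(1-\tau))$ in Lemma \ref{lem3}, we get
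\[
G^-_\chi(a,b)=\int_0^1\psi_\tau(\tau a+(1-\tau)b)\,d\tau.
\]
Thus $G^-_\chi$ is smooth, and by (\ref{W1}) and the spectral theorem,
\begin{equation}\label{WG-}
W(G^-_\chi)=\int_0^1\Tr\psi_\tau(\tau A+(1-\tau)B)\,d\tau=\iint N(xA+yB)\,\varrho(x,y)\,dx\,dy.
\end{equation}
The function $G_\lambda$ in (\ref{G}) is smooth in $(a,b,\lambda)$, so $G^+_\chi$ is smooth as well. By (\ref{W1}) and (\ref{W2}),
\[
W(G_\lambda)=\Tr\bigl(AB^q-\lambda\,\ell(A)+\kappa_\lambda(B)\bigr).
\]
We integrate this against $\chi$ and subtract (\ref{WG-}) to obtain (\ref{PhiW}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4} (i)]
If $\chi$ is supported in $(\|A\|^p\|B\|^q,\infty)$, then $G_\chi^+$ vanishes near $R$. By (\ref{PhiW}), $\Phi_\lambda$ vanishes on that interval.

Let $R'$ be a compact rectangle in the open quadrant that contains $R$ in its interior. On $R'$ we have $G^+_\lambda=0$ for large $\lambda$ and $G^+_\lambda=G_\lambda$ for small $\lambda$. Moreover,
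\[
\kappa_\lambda(b)=\frac{p\lambda^{1/p}b^{q-q/p}-\lambda}{1-p}\quad(p\neq1),\qquad \kappa_\lambda(b)=\lambda\log(\lambda b^{-q})-\lambda\quad(p=1).
\]
So each derivative of $G_\lambda$ in $(a,b)$ stays bounded on $R'$ as $\lambda\to0$. By (\ref{PhiW}) we also have $\Phi_\lambda=W(G_\lambda)$ for small $\lambda$, and so $\Phi_\lambda$ is bounded.

Let $k>1$. Choose $\chi_j\in C_c^\infty(0,\infty)$ with $0\leq\chi_j(\lambda)\leq\lambda^{k-2}$, and with $\chi_j(\lambda)=\lambda^{k-2}$ on $[1/j,j]$. For large $j$ we have
\[
\int_0^\infty\lambda^{k-2}G^+_\lambda\,d\lambda-G^+_{\chi_j}=\int_0^{1/j}(\lambda^{k-2}-\chi_j(\lambda))\,G_\lambda\,d\lambda\quad\text{on }R',
\]
and this tends to $0$ uniformly with all derivatives. From (\ref{layer}) and (\ref{PhiW}) we conclude that
\begin{equation}\label{repreal}
W(a^nb^m)=nk(k-1)\int_0^\infty\lambda^{k-2}\,\Phi_\lambda\,d\lambda,\qquad n=1+p(k-1),\quad m=qk,
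\end{equation}
for all real $k>1$. For integers $n$ and $m$ this is (\ref{rep}).
\end{proof}

\section{The Proof of Positivity}\label{sec5}

\subsection{Positivity of the Weyl Distribution on Convex Functions}

The following proposition contains Stahl's theorem, and we do not claim it as new. For matrices it follows from the planar measure of \cite{DLV}, and for von Neumann algebras see \cite{PRT,DLH}. We include a short proof. Its main device, the integration of a logarithmic determinant along a pencil, is due to Hein\"avaara \cite{Hein}. The operator $S_\alpha$ below is used in \cite{DLV}.

\begin{proposition}\label{prop2}
Let $F$ be smooth on an open rectangle containing $R$, and suppose that $F$, $\partial_aF$ and $\partial_a^2F$ are non-negative there. Then $W(F)\geq0$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $0\leq\psi\in C_c^\infty(\R)$ and $\im z>0$. Put
\[
\Psi(a):=\int(a-\alpha)_+\,\psi(\alpha)\,d\alpha,\qquad P_z(b):=\im\frac1{b-z}>0.
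\]
We show that
\begin{equation}\label{step1}
W(\Psi(a)P_z(b))\geq0.
\end{equation}
We use the elementary formula
\begin{equation}\label{logint}
\int_0^\infty\log|1-\zeta^2/t^2|\,dt=\pi\,|\im\zeta|,\qquad\zeta\in\C,
\end{equation}
in which the integral of the absolute value of the integrand is $O(|\zeta|)$. For $t>0$ let
\[
L_t(a,b):=\log\Bigl|1-\frac{a^2}{t^2(b-z)^2}\Bigr|=\sum_\pm\log|t(b-z)\pm a|-2\log|t(b-z)|.
\]
Each term on the right is a smooth function of one real linear form in $(a,b)$. Let $S_\alpha:=(A-\alpha)(B-z)^{-1}$ for $\alpha\in\R$. By (\ref{W1}), (F1) and (F2),
\begin{equation}\label{WL}
W(L_t(a-\alpha,b))=\sum_\pm\log\Det(I\pm S_\alpha/t)=\int\log|1-\zeta^2/t^2|\,d\beta_{S_\alpha}(\zeta).
\end{equation}

We want to integrate (\ref{WL}) against $\psi(\alpha)\,d\alpha\,dt$ and take the integral inside $W$. If $(a,b)$ ranges over a compact set, then $\zeta:=a/(b-z)$ is bounded and satisfies $|\im\zeta|\geq c|\zeta|$ for some $c>0$. Hence $v:=\zeta^2/(t^2-\zeta^2)$ is $O(\min(1,t^{-2}))$. We have $L_t=-\log|1+v|$ and $\partial_bv=-2v(1+v)/(b-z)$. So for $j\geq1$ the derivative $\partial_b^jL_t$ is the real part of $(b-z)^{-j}$ times a polynomial in $v$ without constant term. Also $-|v|\leq L_t\leq\log(1+|\zeta|^2/t^2)$. Altogether,
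\[
|\partial_b^jL_t|\leq C_j\log(1+t^{-2})\quad\text{for all }j\geq0.
\]
After convolution with $\psi$, the derivatives in $a$ fall on $\psi$. Thus the integral over $t$ converges locally uniformly with all derivatives, and the interchange is justified. Applying (\ref{logint}) on both sides of (\ref{WL}), we obtain
\[
W\Bigl(P_z(b)\int|a-\alpha|\,\psi(\alpha)\,d\alpha\Bigr)=\int\psi(\alpha)\int|\im\zeta|\,d\beta_{S_\alpha}(\zeta)\,d\alpha.
\]
On the other hand, (\ref{W2}) and (F2) give
\[
W((a-\alpha)P_z(b))=\im\Tr S_\alpha=\int\im\zeta\,d\beta_{S_\alpha}(\zeta).
\]
We integrate the last identity against $\psi$ and add it to the previous one. Since $|\im\zeta|+\im\zeta\geq0$, this proves (\ref{step1}).

\emph{Step 2.} If $0\leq g\in C_c^\infty(\R)$, then the Poisson integral $\pi^{-1}\int g(s)P_{s+i\varepsilon}\,ds$ tends to $g$ uniformly with all derivatives as $\varepsilon\to0$. So (\ref{step1}) implies $W(\Psi(a)g(b))\geq0$.

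Every $\phi\in C_c^\infty(\R^2)$ with $\phi\geq0$ is a limit in $C_c^\infty$ of sums of products $\psi(\alpha)g(b)$ of non-negative test functions. To see this, convolve $\phi$ with a product mollifier and take Riemann sums. Hence $W(F_\phi)\geq0$ for
\[
F_\phi(a,b):=\int(a-\alpha)_+\,\phi(\alpha,b)\,d\alpha.
\]

\emph{Step 3.} Let $\phi:=\eta\,\partial_a^2F$, where $0\leq\eta\leq1$ is a smooth cutoff that is supported in the given open rectangle and equals $1$ near $R$. Apply Taylor's formula in $a$, with base point to the left of the support of $\eta$. It shows that near $R$
\[
F-F_\phi=g_0(b)+(a-a_1)\,g_1(b),
\]
with a number $a_1<\min\sigma(A)$ and smooth functions $g_0,g_1\geq0$. By Lemma \ref{lem2},
\[
W(F-F_\phi)=\Tr g_0(B)+\Tr(A-a_1)\,g_1(B)\geq0.
\]
Together with Step 2 this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm4} (ii)}

By (\ref{Gpm}), the function $G_\lambda^+$ is non-negative, non-decreasing and convex in $a$. The same holds for $G^+_\chi$ if $\chi\geq0$. Proposition \ref{prop2} and (\ref{PhiW}) give $\int\chi\,\Phi_\lambda\,d\lambda\geq0$ for all such $\chi$. By continuity, $\Phi_\lambda(A,B)\geq0$ for every $\lambda>0$ and every positive definite pair.

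Now let $A'\leq A$ be positive definite. By (F3) we have $N(xA+yB)\leq N(xA'+yB)$ for $x,y>0$. Since $\nu_\lambda$ is a positive measure, (\ref{Phi}) yields
\[
\Phi_\lambda(A,B)-\Phi_\lambda(A',B)\,\geq\,\Tr(A-A')B^q-\lambda\Tr\bigl(\ell(A)-\ell(A')\bigr).
\]
As $\Phi_\lambda(A',B)\geq0$, inequality (\ref{master}) follows.\qed

\section{Summing up the Proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}\label{sec6}

\subsection{Proof of Theorem \ref{thm2} and Corollary \ref{cor1}}

For $n=1$, and for commuting $A$ and $B$, the two sides of (\ref{E}) are equal. For the remaining cases we prove an inequality with a remainder. For $b,b'\geq0$ let
\[
\omega_q(b,b'):=\int_0^1((1-\tau)b+\tau b')^{2q}\,d\tau-(bb')^q.
\]
This function vanishes for $b=b'$. It is positive for $b\neq b'$, as one sees from $(1-\tau)b+\tau b'>b^{1-\tau}b'^{\,\tau}$ for $0<\tau<1$ and Jensen's inequality.

\begin{proposition}\label{prop3}
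Let $A,B\geq0$, $n\geq2$, $m\geq1$ and $q:=m/n$. There is a constant $c_n>0$, depending only on $n$, such that
\begin{equation}\label{stable}
\cA_{n,m}(A,B)-\Tr(AB^q)^n\,\geq\,c_n\,\frac{\bigl(\int\omega_q\,d\varsigma_{A,B}\bigr)^{2n-3}}{\bigl(1+\|B\|^{3q/2}\Tr A^{3/2}\bigr)^{2n-4}}.
\end{equation}
\end{proposition}

\begin{proof}
Both sides are continuous in $(A,B)$, so we may assume that $A$ and $B$ are positive definite. We take $p=1$. Then (\ref{pq}) holds and $\ell=\log$. Put
\[
X:=B^{q/2}AB^{q/2},\qquad X':=\min(X,\lambda),\qquad A':=B^{-q/2}X'B^{-q/2}.
\]
The operator $A'$ is positive definite, and $A'\leq A$. We have $\Tr(A-A')B^q=\Tr(X-X')$, and (F1) gives $\Tr(\log A-\log A')=\Tr(\log X-\log X')$. By (\ref{Gtrunc}), the right-hand side of (\ref{master}) is therefore $\Tr G^+_\lambda(X,1)$. Thus
\[
D(\lambda):=\Phi_\lambda(A,B)-\Tr G^+_\lambda(X,1)\,\geq\,0.
\]
For real $j>1$ we use (\ref{repreal}) and (\ref{layer}) with $k=j$, and find
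\begin{equation}\label{delta}
\delta_j:=W(a^jb^{jq})-\Tr X^j=j^2(j-1)\int_0^\infty\lambda^{j-2}D(\lambda)\,d\lambda\,\geq\,0.
\end{equation}
The number $\delta_n$ is the left-hand side of (\ref{stable}), so (\ref{E}) is proved.

H\"older's inequality in (\ref{delta}) gives $\delta_2^{\,2n-3}\leq C_n\,\delta_{3/2}^{\,2n-4}\,\delta_n$. By (\ref{W3}) we have $\delta_2=\int\omega_q\,d\varsigma_{A,B}$. Finally, we apply Proposition \ref{prop2} to $F=a^{3/2}(M-b^{3q/2})$ with $M>\|B\|^{3q/2}$, and let $M$ decrease to this bound. It follows that
\[
\delta_{3/2}\leq W(a^{3/2}b^{3q/2})\leq\|B\|^{3q/2}\Tr A^{3/2}.
\]
These three relations imply (\ref{stable}).
\end{proof}

The right-hand side of (\ref{stable}) is positive unless $\varsigma_{A,B}$ is concentrated on the diagonal, that is, unless $AB=BA$. This completes the proof of Theorem \ref{thm2}.

As observed in \cite{Haegele}, inequality (\ref{E}) and (\ref{ALT}) give
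\[
\cA_{n,m}(e^H,e^K)\geq T_n(e^{nH},e^{mK})\geq\Tr e^{nH+mK}.
\]
If $n+m\geq3$, we may assume $n\geq2$ by symmetry. The first inequality is then strict unless $HK=KH$. This proves Corollary \ref{cor1}.\qed

\subsection{Proof of Theorem \ref{thm1}}

For $n=1$, and for commuting $A$ and $B$, (\ref{main1}) is an identity. Let $n\geq2$ and $H:=A-tB$. We apply Proposition \ref{prop3} to the pair $(B,\,I+H/m)$ with $m>\|H\|$, and let $m\to\infty$.

By (\ref{W}), $W_{B,I+H/m}$ is the image of $W_{B,H}$ under $(a,b)\mapsto(a,1+b/m)$. Hence
\begin{align*}
\cA_{n,m}(B,I+H/m)&=W_{B,H}\bigl(a^n(1+b/m)^m\bigr)\\
&\longrightarrow W_{B,H}(a^ne^b)=\frac{d^n}{ds^n}\Big|_{s=0}\Tr e^{H+sB}=(-1)^nf^{(n)}(t).
\end{align*}
Also $(I+H/m)^{m/n}\to e^{H/n}$ in norm. So the left-hand side of (\ref{stable}) tends to the difference of the two sides of (\ref{main1}).

On the right-hand side of (\ref{stable}) the denominator stays bounded. The integral in the numerator equals $\int\omega_{m/n}(1+b/m,1+b'/m)\,d\varsigma_{B,H}(b,b')$, which tends to
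\[
\int\Bigl(\int_0^1e^{2((1-\tau)b+\tau b')/n}\,d\tau-e^{(b+b')/n}\Bigr)\,d\varsigma_{B,H}(b,b').
\]
By strict convexity the integrand is positive for $b\neq b'$, and it vanishes for $b=b'$. So the limit is positive unless $B$ commutes with $H$, and hence with $A$. This proves (\ref{main1}) and its equality case.

The bound with $T_k$ holds for $k\geq n$ by (\ref{main1}) and (\ref{ALT}). It fails for $k<n$ by Proposition \ref{prop1} (i).\qed

\subsection{Proof of Theorem \ref{thm3}}

Let $k\geq k_*$. Since $n,m\geq2$, we have $k>1$. Put $p:=(n-1)/(k-1)$ and $q:=m/k$. Then
\[
\frac1p+\frac1q-1=\frac{k(n+m-1)-nm}{m(n-1)}\geq0,
\]
so (\ref{pq}) holds. Since $E_{A+\varepsilon I}=E_A$, we may assume that $A$ and $B$ are positive definite.

The operator $Y:=E_A(B^q)$ is positive definite and commutes with $A$. Define $A':=\min(A,(\lambda Y^{-1})^{1/p})$ by the joint functional calculus of $A$ and $Y$. Then $A'$ is positive definite and $A'\leq A$. As $A-A'$ commutes with $A$, we have $\Tr(A-A')B^q=\Tr(A-A')Y$. Now (\ref{master}) and (\ref{Gtrunc}) give
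\[
\Phi_\lambda(A,B)\geq\Tr G^+_\lambda(A,Y^{1/q}).
\]
We multiply by $nk(k-1)\lambda^{k-2}$ and integrate. By (\ref{rep}) and (\ref{layer}) the result is $\cA_{n,m}(A,B)\geq\Tr A^nY^k$, which is (\ref{main3}).

For $k<k_*$, inequality (\ref{main3}) fails by Proposition \ref{prop1} (ii) with $c$ close to $1$.\qed

\section{Proof of Proposition \ref{prop1}}\label{sec7}

We use the relations $PQP=cP$ and $QPQ=cQ$.

(i) For each $s>0$ the contraction $e^{sA}$ tends to $Q$ as $\tau\to\infty$. Hence $T_k(B^n,e^A)\to\Tr(QPQ)^k=c^k$. By Duhamel's formula, $(-1)^nf^{(n)}(0)$ is the mean of
\[
\Tr e^{s_0A}Be^{s_1A}\cdots Be^{s_nA}
\]
over the simplex $s_j>0$, $s_0+\dots+s_n=1$. By dominated convergence it tends to $\Tr Q(PQ)^n=c^n$.

(ii) The first two identities follow directly from the relations above. The trace of a word in $P$ and $Q$ that contains both letters is $c^r$, where $r$ is the number of places at which $P$ is cyclically followed by $Q$. There are $n+m$ places. At each of them this happens for the fraction $nm/((n+m)(n+m-1))$ of all words. So the mean of $r$ is $k_*$, and expanding $c^r$ at $c=1$ gives the assertion.\qed

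\begin{thebibliography}{99}

\bibitem{AL} M.~Aizenman and E.~H. Lieb. On semi-classical bounds for eigenvalues of Schr\"odinger operators. \emph{Phys. Lett. A}, 66:427--429, 1978.

\bibitem{Anderson} R.~F.~V. Anderson. The Weyl functional calculus. \emph{J. Funct. Anal.}, 4:240--267, 1969.

\bibitem{Araki} H.~Araki. On an inequality of Lieb and Thirring. \emph{Lett. Math. Phys.}, 19:167--170, 1990.

\bibitem{BMV} D.~Bessis, P.~Moussa, and M.~Villani. Monotonic converging variational approximations to the functional integrals in quantum statistical mechanics. \emph{J. Math. Phys.}, 16:2318--2325, 1975.

\bibitem{Brown} L.~G. Brown. Lidskii's theorem in the type II case. In \emph{Geometric methods in operator algebras (Kyoto, 1983)}, pages 1--35. Longman, 1986.

\bibitem{ChaLee} H.~Cha and J.~Lee. One-parameter counterexamples to the refined Bessis--Moussa--Villani conjecture. arXiv:2603.19927, 2026.

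\bibitem{Dinh} T.~H. Dinh. On the failure of the upper bound in the refined BMV conjecture and a pinching correction. arXiv:2605.17782, 2026.

\bibitem{DLH} T.~H. Dinh, C.~T. Le, and M.~T. Ho. The corrected BMV conjecture and centrality in finite von Neumann algebras. arXiv:2612.04952, 2026.

\bibitem{DLV} T.~H. Dinh, C.~T. Le, and T.~D. Vuong. Positive planar measures for spectral pinching and the corrected BMV conjecture. arXiv:2610.31851, 2026.

\bibitem{Eremenko} A.~Eremenko. Herbert Stahl's proof of the BMV conjecture. \emph{Sb. Math.}, 206:87--92, 2015.

\bibitem{FL} P.~J. Forrester and D.-Z. Liu. Raney distributions and random matrix theory. \emph{J. Stat. Phys.}, 158:1051--1082, 2015.

\bibitem{FK} B.~Fuglede and R.~V. Kadison. Determinant theory in finite factors. \emph{Ann. of Math.}, 55:520--530, 1952.

\bibitem{Haegele} D.~H\"agele. On the lower bound of the refined Bessis--Moussa--Villani conjecture: proof of the cases $S_{6,3}$ and $S_{7,3}$ for $3\times3$ matrices. arXiv:2611.00129, 2026.

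\bibitem{Hein} O.~Hein\"avaara. Tracial joint spectral measures. \emph{Invent. Math.}, 239:505--526, 2025.

\bibitem{Hoermander} L.~H\"ormander. \emph{The analysis of linear partial differential operators I}. Springer, 1983.

\bibitem{Kosaki} H.~Kosaki. An inequality of Araki--Lieb--Thirring (von Neumann algebra case). \emph{Proc. Amer. Math. Soc.}, 114:477--481, 1992.

\bibitem{LW} A.~Laptev and T.~Weidl. Sharp Lieb--Thirring inequalities in high dimensions. \emph{Acta Math.}, 184:87--111, 2000.

\bibitem{LS} E.~H. Lieb and R.~Seiringer. Equivalent forms of the Bessis--Moussa--Villani conjecture. \emph{J. Stat. Phys.}, 115:185--190, 2004.

\bibitem{LT} E.~H. Lieb and W.~Thirring. Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities. In \emph{Studies in Mathematical Physics}, pages 269--303. Princeton University Press, 1976.

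\bibitem{MPZ} W.~M{\l}otkowski, K.~A. Penson, and K.~\.{Z}yczkowski. Densities of the Raney distributions. \emph{Doc. Math.}, 18:1573--1596, 2013.

\bibitem{DLMF} F.~W.~J. Olver et al., editors. \emph{NIST handbook of mathematical functions}. Cambridge University Press, 2010.

\bibitem{OQP} Open Quantum Problems, IQOQI Vienna. Problem 40: Refinement of the Bessis--Moussa--Villani conjecture (proposed by D.~H\"agele).

\bibitem{PRT} L.~P\u{a}unescu, F.~R\u{a}dulescu, and A.~Thom. The Bessis--Moussa--Villani conjecture in finite von Neumann algebras. arXiv:2611.23122, 2026.

\bibitem{Stahl} H.~R. Stahl. Proof of the BMV conjecture. \emph{Acta Math.}, 211:255--290, 2013.

\end{thebibliography}
\end{document}
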